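\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathbf B}
\newcommand{\M}{\mathbf M}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Suspensions of conjugate varieties and roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an automorphism of $\C$ preserves the stable homotopy types of all smooth projective varieties with absolute Hodge determinant classes if and only if it fixes the maximal real abelian extension of $\Q$. One suspension then suffices. The Hodge conjecture predicts that the condition on determinant classes always holds. Without it, we prove that the wedge of two copies of the suspension is preserved for every smooth projective variety if and only if the square of the automorphism fixes all roots of unity. The necessity of both criteria is shown by rational varieties, whose stable self-equivalences we control by means of the Segal conjecture.
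\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective variety. Applying an automorphism $\sigma$ of $\C$ to its equations produces the conjugate variety $X^\sigma$. The two varieties have the same underlying scheme, and so \'etale cohomology provides a ring isomorphism
\begin{equation}\label{eq:c}
c_\sigma:H^\ast(X,\widehat\Z)\stackrel{\sim}\longrightarrow H^\ast(X^\sigma,\widehat\Z).
\end{equation}
By Artin and Mazur \cite{AM}, it comes from an equivalence of profinite homotopy types. The homotopy types themselves can differ.

\begin{theorem}[Serre \cite{serre}]\label{thm:serre}
The fundamental group of a smooth complex projective variety is not invariant under conjugation.
\end{theorem}

Abelson \cite{abelson} found topologically distinct conjugates with finite fundamental group. Charles \cite{charles} showed that conjugation can change the real cohomology algebra, and Schreieder \cite{schreieder} showed that this happens for simply connected varieties. Recently, Shen and Zhang \cite{SZ} distinguished conjugate character varieties by their integral cohomology rings. Moreover, every element of $\Gal(\overline\Q/\Q)$ other than the identity and complex conjugation changes the fundamental group of some surface. This is due to Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ}, following work of Bauer, Catanese and Grunewald \cite{BCG}.

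In the opposite direction, Reed \cite{reed} raised the problem of finding the conditions under which conjugation preserves the topology. We study this problem for the stable homotopy type, that is, for the homotopy type of a high iterated suspension. The stable homotopy type determines all generalized cohomology groups together with their stable operations. Fundamental groups and cup products are lost under suspension, so the results above do not tell us which automorphisms of $\C$ preserve it. The answer turns out to be governed by the cyclotomic character
\[
\chi=(\chi_p)_p:\Aut(\C)\longrightarrow\widehat\Z^\times=\prod_p\Z_p^\times ,
\]
which is defined by $\sigma(\zeta)=\zeta^{\chi(\sigma)}$ for all roots of unity $\zeta$.

\subsection{Automorphisms which preserve stable homotopy types}
Let $k$ be even and put $b=b_k(X)$. The line
\[
\textstyle\bigwedge^{b}H^k(X,\Q)\subseteq H^{kb}(X^b,\Q)
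\]
consists of Hodge classes, which we call the \emph{determinant classes} of $X$. According to the Hodge conjecture they are algebraic, and hence absolute Hodge in the sense of Deligne \cite{deligne}. They are known to be absolute Hodge if $H^{2\ast}(X,\Q)$ is spanned by algebraic classes, or if the motive of $X$ lies in the category generated by abelian varieties \cite{deligne,DM}. Our main result is the following.

\begin{theorem}\label{thm:main}
For $\sigma\in\Aut(\C)$, the following are equivalent.
\begin{enumerate}
\item $\chi(\sigma)=\pm1$, that is, $\sigma$ fixes $\cos(2\pi/N)$ for every $N$.
\item The suspensions $\Sigma X$ and $\Sigma X^\sigma$ are homotopy equivalent for every smooth projective variety $X$ whose determinant classes are absolute Hodge.
\item $X$ and $X^\sigma$ are stably homotopy equivalent for every smooth projective rational variety $X$ such that $H^{2\ast}(X,\Q)$ is spanned by algebraic classes.
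\end{enumerate}
\end{theorem}

Thus, on the varieties in (2), a single suspension makes the action of $\Aut(\C)$ factor through the abelian group $\widehat\Z^\times/\pm1$, and no number of further suspensions makes it factor through a proper quotient of that group. The second assertion follows from a more precise result.

\begin{theorem}\label{thm:examples}
For every $N\geq3$ there is a smooth projective rational variety $W$, with $H^{2\ast}(W,\Q)$ spanned by algebraic classes, which has the following property. Let $\sigma,\tau\in\Aut(\C)$ and $\ell\geq1$. If the wedge of $\ell$ copies of $W^\sigma$ is stably homotopy equivalent to the wedge of $\ell$ copies of $W^\tau$, then
\[
\chi(\sigma)^\ell\equiv\pm\chi(\tau)^\ell\pmod N .
\]
\end{theorem}

In particular, $W$ is simply connected and its conjugates have at least $\varphi(N)/2$ distinct stable homotopy types, where $\varphi$ is Euler's function.

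\subsection{Arbitrary smooth projective varieties}
The hypothesis on determinant classes is only needed to compare certain signs at different primes. We are not able to remove it from Theorem \ref{thm:main}, see Remark \ref{rem:signs}. The signs cancel for two copies of a variety, and this gives a criterion which involves no hypothesis on Hodge classes.

\begin{theorem}\label{thm:two}
For $\sigma\in\Aut(\C)$, the following are equivalent.
\begin{enumerate}
\item $\chi(\sigma)^2=1$, that is, $\sigma$ fixes $\cos(2\pi/N)$ for every prime power $N$.
\item $\Sigma X\vee\Sigma X\simeq\Sigma X^\sigma\vee\Sigma X^\sigma$ for every smooth projective variety $X$.
\item $X\vee X$ and $X^\sigma\vee X^\sigma$ are stably homotopy equivalent for every smooth projective variety $X$.
\end{enumerate}
\end{theorem}

\subsection{Applications to varieties with given field of definition}
For an individual variety, only the real abelian subfields of a field of definition matter. The following theorem contains the implications (1)$\Rightarrow$(2) of Theorems \ref{thm:main} and \ref{thm:two} as the case $K=\C$.

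\begin{theorem}\label{thm:field}
Let $X$ be a smooth projective variety defined over a subfield $K\subseteq\C$, and let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item If $\sigma$ fixes $K\cap\Q(\cos(2\pi/N))$ pointwise for every $N$, and the determinant classes of $X$ are absolute Hodge, then $\Sigma X\simeq\Sigma X^\sigma$.
\item If $\sigma$ fixes $K\cap\Q(\cos(2\pi/N))$ pointwise for every prime power $N$, then
\[
\Sigma X\vee\Sigma X\simeq\Sigma X^\sigma\vee\Sigma X^\sigma\quad\text{and}\quad\Sigma(X\times X)\simeq\Sigma(X^\sigma\times X^\sigma).
\]
\end{enumerate}
\end{theorem}

For instance, (2) applies to every $\sigma$ if $K=\Q(\zeta_{12})$, which is the field of definition of one series of examples in \cite{schreieder}. Serre's example for Theorem \ref{thm:serre} at the prime $23$ is defined over the Hilbert class field of $\Q(\sqrt{-23})$, whose only real abelian subfield is $\Q$. It is a free quotient of the product of a Fermat hypersurface with an abelian variety, so the Hodge classes on its powers are absolute \cite[\S6]{DM}. We obtain:

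\begin{corollary}
All conjugates of this example of Serre become homotopy equivalent after one suspension.
\end{corollary}

\subsection{Constructions and methods of proof}
We prove Theorem \ref{thm:field} in Section \ref{sec:positive}. Whether two suspensions with equivalent completions are homotopy equivalent is a question about determinants on homology. This principle comes from Zabrodsky's work on the Mislin genus, see \cite{zabrodsky,mcgibbon}. A polarization shows that the determinants of (\ref{eq:c}) are powers of $\chi(\sigma)$, up to a sign at each prime. Abelian Galois actions of a different kind, on normal invariants and manifold structures, appear in the work of Sullivan \cite{sullivan} and Hu \cite{hu}.

For Theorem \ref{thm:examples} we need a variety whose $p$-adic stable self-equivalences cannot make up for these powers of $\chi(\sigma)$. In Section \ref{sec:groups} we construct central extensions of finite $p$-groups by a circle, such that endomorphisms have degree $0$ or $1$ on the circle modulo a prescribed power of $p$. In Section \ref{sec:stable} the Segal conjecture turns this rigidity into a statement about stable maps. For a spectrum built from a wreath product of our groups, the determinants of any self-equivalence in successive degrees then satisfy a linear recurrence. In Section \ref{sec:varieties} we realize this spectrum in a large range by a blow-up of projective space, and we show that the powers of $\chi(\sigma)$ violate the recurrence. The center of the blow-up is obtained by the method of Godeaux and Serre \cite{serre58}. Blowing up along an example, in order to move it to a chosen birational class, is a device used in \cite[Section 7]{schreieder}.

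\subsection{Conventions}
Varieties are connected and carry the analytic topology. For a space or spectrum $E$, we denote its $p$-completion by $E^\wedge_p$. Homology and cohomology with coefficients in $\Z_p$ are the inverse limits of those with coefficients in $\Z/p^i$. Determinants are taken modulo torsion. We write $\Sigma^\infty$ and $\Sigma^\infty_+$ for reduced and unreduced suspension spectra, and $E_{\leq n}$ for the Postnikov truncation of a spectrum. The circle group is denoted by $T$ and the $p$-adic valuation by $v_p$.

\section{Preliminaries}
\subsection{Completed suspensions of conjugate varieties}
We need the comparison theorem of Artin and Mazur in the following form.

\begin{lemma}\label{lem:AM}
Let $X$ be a smooth projective variety and let $\sigma\in\Aut(\C)$. For every prime $p$ there is a map $\Sigma X^\sigma\to(\Sigma X)^\wedge_p$ which induces the \'etale comparison isomorphism on cohomology with coefficients in $\Z/p^i$, for all $i$.
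\end{lemma}

\begin{proof}
By \cite[Theorem 12.9]{AM}, the profinite completions of $X$ and $X^\sigma$ are both given by the \'etale homotopy type of the underlying scheme. Hence there is a bijection of pointed homotopy sets $[X,F]\cong[X^\sigma,F]$, natural in the connected space $F$, whenever $F$ has finitely many nonzero homotopy groups and all of them are finite. For Eilenberg--MacLane spaces it is the comparison isomorphism. If $F$ is simply connected, we apply this to $\Omega F$ and obtain $[\Sigma X,F]\cong[\Sigma X^\sigma,F]$.

The space $(\Sigma X)^\wedge_p$ is the homotopy limit of a tower of such simply connected spaces $F_s$, with $\varinjlim H^\ast(F_s,\Z/p^i)=H^\ast(\Sigma X,\Z/p^i)$, see \cite[Chapter III]{BK}. The maps $\Sigma X\to F_s$ give compatible homotopy classes $\Sigma X^\sigma\to F_s$. Any lift of these to the homotopy limit has the required property.
\end{proof}

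\subsection{The Segal conjecture}
Let $F$ be a finite group and $\Gamma$ a compact Lie group. Let $A(F,\Gamma)$ be the free abelian group on the conjugacy classes of pairs $(H,\psi)$, where $H\subseteq F$ is a subgroup and $\psi:H\to\Gamma$ is a homomorphism. It is a module over the Burnside ring of $F$, whose augmentation ideal we denote by $\mathfrak a$. A pair $(H,\psi)$ defines a stable map from $BF$ to $B\Gamma$, namely the transfer to $BH$ followed by $B\psi$. Building on Carlsson's theorem \cite{carlsson}, May, Snaith and Zelewski \cite{MSZ} proved that this induces an isomorphism
\begin{equation}\label{eq:segal}
A(F,\Gamma)^\wedge_{\mathfrak a}\stackrel{\sim}\longrightarrow[\Sigma^\infty_+BF,\Sigma^\infty_+B\Gamma].
\end{equation}

\begin{lemma}\label{lem:segal}
Let $F$ be a finite $p$-group and let $f:\Sigma^\infty_+BF\to(\Sigma^\infty_+B\Gamma)^\wedge_p$ be a map. Then there are finitely many pairs $(H_i,\psi_i)$ and integers $n_i$ such that
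\[
f^\ast y=\sum_i n_i\tr_{H_i}^F(\psi_i^\ast y)\quad\text{for all }y\in H^{>0}(B\Gamma,\Z_p).
\]
\end{lemma}

\begin{proof}
Only the restriction of $f$ to the summand $\Sigma^\infty BF$ matters. This spectrum becomes trivial after inverting $p$, whereas $p$ is invertible on the fiber of a $p$-completion map. So the restriction lifts to $\Sigma^\infty_+B\Gamma$, and (\ref{eq:segal}) applies. Since $\mathfrak a$ is finitely generated, $A(F,\Gamma)^\wedge_{\mathfrak a}$ is the sum of the image of $A(F,\Gamma)$ and of $\mathfrak a\cdot A(F,\Gamma)^\wedge_{\mathfrak a}$. The class of $F/H$ in the Burnside ring acts on the cohomology of $BF$ as multiplication by $[F:H]$. Hence $\mathfrak a$ acts as zero, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:field}}\label{sec:positive}
Let $X$ be a smooth projective variety of dimension $n$, with Betti numbers $b_k$. We choose bases of the integral cohomology of $X$ and $X^\sigma$ modulo torsion, and we let $\delta_k(\sigma)\in\widehat\Z^\times$ be the determinant of $c_\sigma$ in degree $k$. Note that $kb_k$ is always even.

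\begin{lemma}\label{lem:det}
We have $\delta_k(\sigma)=\varepsilon_k\cdot\chi(\sigma)^{-kb_k/2}$, where $\varepsilon_k\in\widehat\Z^\times$ satisfies $\varepsilon_k^2=1$. If the determinant classes of $X$ are absolute Hodge, then $\varepsilon_k=\pm1$ for all $k$.
\end{lemma}

\begin{proof}
Put $u=\chi(\sigma)$ and define $\varepsilon_k$ by the stated formula. \'Etale cycle classes of codimension $j$ have coefficients in $\widehat\Z(j)$ and depend only on the underlying scheme. Therefore $c_\sigma[Z]=u^{-j}[Z^\sigma]$ for every cycle $Z$ of codimension $j$. Poincar\'e duality gives $\delta_k\delta_{2n-k}=\pm u^{-nb_k}$, so we may assume $k\leq n$.

Let $h$ be an ample class. By the hard Lefschetz theorem, the integral bilinear form $\omega(x,y)=\int_Xx\cup y\cup h^{n-k}$ on $H^k$ is nondegenerate. The corresponding form on $X^\sigma$ satisfies
\[
\omega^\sigma(c_\sigma x,c_\sigma y)=u^{-k}\omega(x,y).
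\]
Taking determinants shows that $\varepsilon_k^2=\det\omega/\det\omega^\sigma$ is rational. The only rational numbers in $\widehat\Z^\times$ are $\pm1$, and $-1$ is not a square there. Hence $\varepsilon_k^2=1$.

For the second assertion it suffices to see that $\varepsilon_k$ is rational. If $k$ is odd, then $\omega$ is alternating and we take Pfaffians instead of determinants. If $k$ is even, let $\xi$ and $\xi'$ be the determinant classes given by our bases. The $\sigma$-conjugate of the \'etale class of $\xi$, with coefficients twisted by $kb_k/2$, is $u^{kb_k/2}c_\sigma(\xi)=\varepsilon_k\xi'$. This class is rational because $\xi$ is absolute Hodge.
\end{proof}

The next proposition is a version of Zabrodsky's criterion, cf.\ \cite{zabrodsky,mcgibbon}. We include a proof.

\begin{proposition}\label{prop:genus}
Let $X$ and $Y$ be finite connected CW complexes. Suppose that for every prime $p$ we are given a map $f_p:\Sigma Y\to(\Sigma X)^\wedge_p$ which is an isomorphism on mod $p$ homology. Suppose that, with respect to fixed integral bases, the determinant of $f_p$ on $H_k(-,\Z_p)$ is a sign which depends on $k$ but not on $p$. Then $\Sigma Y\simeq\Sigma X$.
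\end{proposition}

\begin{proof}
The group $[\Sigma Y,\Sigma X]$ is finitely generated and nilpotent. Its rationalization is $[\Sigma Y,(\Sigma X)_\Q]$, and its pro-$p$ completion is $[\Sigma Y,(\Sigma X)^\wedge_p]$, see \cite[V.5 and VI.7]{BK}. Let $\Lambda$ be the image of the homomorphism
\[
[\Sigma Y,\Sigma X]\longrightarrow\mathcal H:=\bigoplus_{k>0}\Hom\bigl(H_k(\Sigma Y,\Z),H_k(\Sigma X,\Z)\bigr).
\]
Both suspensions are rationally wedges of spheres, so $\Lambda\otimes\Q=\mathcal H\otimes\Q$. Hence $t\mathcal H\subseteq\Lambda$ for some integer $t\geq1$. The maps $f_p$ induce an element $f\in\Lambda\otimes\widehat\Z$.

Write each integral homology group as the sum of a free group and its torsion subgroup. In each degree, $f$ then has three components: an isomorphism between the torsion subgroups, a homomorphism from the free part to the torsion subgroup, and a square matrix over $\widehat\Z$ of determinant $\pm1$. The first two are defined over $\Z$. Since $SL_b(\Z)\to SL_b(\Z/t)$ is surjective for all $b$, the third is congruent modulo $t$ to an invertible integral matrix. We thus find an isomorphism $f'\in\mathcal H$ with $f'\equiv f$ modulo $t\mathcal H\otimes\widehat\Z$. It follows that $f'\in\Lambda$. A map which induces $f'$ is a homotopy equivalence by Whitehead's theorem.
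\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Let $F\subseteq\C$ be a Galois extension of $\Q$ such that $\sigma$ fixes $K\cap F$. Since $\Gal(KF/K)\cong\Gal(F/K\cap F)$, some $\gamma\in\Aut(\C/K)$ agrees with $\sigma$ on $F$. Then $\sigma'=\sigma\gamma^{-1}$ fixes $F$, and $X^{\sigma'}\cong X^\sigma$.

For (1), we let $F$ be the maximal real abelian extension of $\Q$. Then $\chi(\sigma')=\pm1$, so $\delta_k(\sigma')=\pm1$ by Lemma \ref{lem:det}. Proposition \ref{prop:genus} applies to the maps of Lemma \ref{lem:AM}.

For (2), we treat each prime $p$ separately and take $F=\bigcup_i\Q(\cos(2\pi/p^i))$. This gives $\sigma_p\in\Aut(\C)$ with $X^{\sigma_p}\cong X^\sigma$ and $\chi_p(\sigma_p)=\pm1$. By Lemma \ref{lem:det}, the $p$-component $\delta_{k,p}$ of $\delta_k(\sigma_p)$ is $\pm1$. At the prime $p$ we now use the comparison maps for $\sigma_p$. Their determinants in degree $k>0$ on $X\vee X$ and on $X\times X$ are
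\[
\delta_{k,p}^2=1\quad\text{and}\quad\prod_{i+j=k}\delta_{i,p}^{b_j}\,\delta_{j,p}^{b_i}=\prod_i\delta_{i,p}^{2b_{k-i}}=1
\]
respectively. We conclude again by Proposition \ref{prop:genus}.
\end{proof}

\begin{remark}\label{rem:signs}
The element $\varepsilon_k$ consists of one sign for each prime. The proof of (1) only uses that, for even $k$, these signs agree. We do not know how to prove this for an arbitrary smooth projective variety.
\end{remark}

\section{Some compact Lie groups with few homomorphisms}\label{sec:groups}
In this section we fix a prime $p$, an integer $a\geq1$, and a multiple $w$ of $\varphi(p^a)$ with $w\geq\max(a,3)$. We put $\nu=2a(w+1)$.

\subsection{A commutator word}
Define words in two letters by
\[
v_3(g,h)=\bigl[\,[[g,h],g],\,[[g,h],h]\,\bigr]\quad\text{and}\quad v_{i+1}(g,h)=\bigl[[g,h],v_i(g,h)\bigr].
\]
We only use the word with index $w$, which we denote by $\mathbf v$. Let $V(A,B)$ be the noncommutative polynomial given by the same brackets, read as ring commutators. It is homogeneous of degree $2w$. If $(A',B')$ is obtained from $(A,B)$ by a linear substitution of determinant $D$, then
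\begin{equation}\label{eq:V}
V(A',B')=D^w\cdot V(A,B),
\end{equation}
because $[A,B]$ and, for fixed $C$, the expression $[[C,A],[C,B]]$ are alternating and bilinear in $A$ and $B$. For the lexicographic order with $A>B$, the leading term of $V$ is $\pm AABABB(AB)^{w-3}$. In particular, $V$ is nonzero modulo $p$.

Consider the algebra of noncommutative polynomials in $A$ and $B$ over $\Z/p^\nu$, modulo all monomials of degree greater than $2w$. The units $\alpha=1+A$ and $\beta=1+B$ generate a finite $p$-group $P$. The element
\[
z:=\mathbf v(\alpha,\beta)=1+V(A,B)
\]
is central of order $p^\nu$. We identify it with $e^{2\pi i/p^\nu}\in T$ and form the central product
\[
G_p:=(P\times T)/\langle(z,e^{-2\pi i/p^\nu})\rangle .
\]
This compact Lie group contains $P$, and its identity component is the central circle $T$.

The coefficients of $A$ and $B$ define a homomorphism $G_p\to(\Z/p^\nu)^2$ which is trivial on $T$. For $g,h\in G_p$, let $\det(g,h)\in\Z/p^\nu$ be the determinant of their images. The commutator $[g,h]$ lies in $P$ and equals $1+\det(g,h)[A,B]$ up to terms of higher degree. Together with (\ref{eq:V}), this shows
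\begin{equation}\label{eq:law}
\mathbf v(g,h)=z^{\det(g,h)^w},\qquad\text{and}\qquad\det(g,h)=0\ \text{ if }gh=hg.
\end{equation}

\subsection{Homomorphisms from subgroups of small index}\label{subsec:rigid}
Let $d\geq1$ and put
\[
\Gamma:=T\times G_p^d .
\]
We number the factors by $0,1,\ldots,d$. The identity component $S=T^{d+1}$ is central. Let $S_k\subseteq S$ be the subgroup killed by $p^k$, and let $\Gamma_k=P^d\cdot S_k$. This is a finite $p$-group.

\begin{lemma}\label{lem:rigid}
Let $k\geq k'\geq\nu$. Let $H\subseteq\Gamma_k$ be a subgroup of index less than $p^a$ which contains $S_{k'}$, and let $\psi:H\to\Gamma$ be a homomorphism with $\psi(S_{k'})\subseteq S$. Let $(\kappa_{lj})_{0\leq l,j\leq d}$ be an integral matrix which describes $\psi$ on $S_{k'}$, where $\kappa_{lj}$ maps the $j$-th factor to the $l$-th. Then, modulo $p^a$:
\begin{enumerate}
\item the row $(\kappa_{01},\ldots,\kappa_{0d})$ is zero;
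\item for $l\geq1$, the row $(\kappa_{l1},\ldots,\kappa_{ld})$ is zero or a standard basis vector.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p^s$ be the index of $H$. Subgroups of finite $p$-groups are subnormal, so $H$ contains all $p^s$-th powers. For $j\geq1$, let $\alpha_j,\beta_j,z_j$ be the copies of $\alpha,\beta,z$ in the $j$-th factor. Fix $l$, and let $g_j$ and $h_j$ be the $l$-th components of $\psi(\alpha_j^{p^s})$ and $\psi(\beta_j^{p^s})$. By (\ref{eq:law}), we have $\mathbf v(\alpha_j^{p^s},\beta_j^{p^s})=z_j^{p^{2ws}}$. Applying $\psi$ gives
\[
\mathbf v(g_j,h_j)=z^{\kappa_{lj}p^{2ws}} .
\]
For $l=0$ the left hand side is trivial. As $\nu-2ws\geq a$, this proves (1).

Let $l\geq1$ and let $D_j$ be an integer which represents $\det(g_j,h_j)$. Then (\ref{eq:law}) yields
\[
\kappa_{lj}\,p^{2ws}\equiv D_j^w\pmod{p^\nu}.
\]
Suppose that $v_p(\kappa_{lj})<a$. The left hand side then has valuation less than $\nu$, so $w$ divides $v_p(\kappa_{lj})$. Since $w\geq a$, we get $v_p(\kappa_{lj})=0$ and $v_p(D_j)=2s$. Hence
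\[
\kappa_{lj}\equiv(D_j/p^{2s})^w\equiv1\pmod{p^a}.
\]
Finally, suppose that this happens for two indices $i\neq j$. The elements $g_i,h_i$ commute with $g_j,h_j$, so (\ref{eq:law}) gives
\[
D_iD_j\equiv\det(g_i,g_j)\det(h_i,h_j)-\det(g_i,h_j)\det(h_i,g_j)\equiv0\pmod{p^\nu}.
\]
This contradicts $v_p(D_iD_j)=4s<\nu$, and (2) follows.
\end{proof}

\section{Determinants of stable self-equivalences}\label{sec:stable}
\subsection{Stable self-maps of $B\Gamma$}
We keep the notation of Section \ref{sec:groups} and put $\B=(\Sigma^\infty_+B\Gamma)^\wedge_p$. Let
\[
R=H^\ast(BS,\Z_p)=\Z_p[e,x_1,\ldots,x_d],
\]
where $e$ belongs to the factor with number $0$. We write $R_j$ for the homogeneous polynomials of degree $j$ and view them as functions on the cocharacter lattice of $S$. Since $S$ is central, restriction identifies $H^{2j}(\B,\Z_p)\otimes\Q$ with $R_j\otimes\Q$.

We call an endomorphism of the ring $R/p^a$ \emph{special} if it sends $e$ to a scalar multiple of $e$, and each $x_l$ either to a scalar multiple of $e$ or to the sum of such a multiple and one of $x_1,\ldots,x_d$. Lemma \ref{lem:rigid} says that the matrix $\kappa$ induces a special endomorphism.

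\begin{proposition}\label{prop:special}
For every $J\geq1$ and all sufficiently large $n\geq2J$, the following holds. The action of any self-map of $\B_{\leq n}$ on cohomology preserves $R_1\oplus\cdots\oplus R_J$, and on this module it agrees modulo $p^a$ with an integral linear combination of special endomorphisms.
\end{proposition}

\begin{proof}
We first treat a self-map $\theta$ of $\B$ itself. Let $b\geq\nu$ be a large integer, let $p^c$ be the order of $\Gamma/S$, and put $k=2b+c$. By Lemma \ref{lem:segal}, there are subgroups $H_i\subseteq\Gamma_k$, homomorphisms $\psi_i:H_i\to\Gamma$ and integers $n_i$ with
\[
(\theta^\ast y)|_{\Gamma_k}=\sum_in_i\tr_{H_i}^{\Gamma_k}(\psi_i^\ast y)
\]
for all $y\in H^{2j}(B\Gamma,\Z_p)$ with $j\geq1$. Let $\lambda:T\to S$ be a primitive cocharacter, and let $C\subseteq S_b$ be the image of the $p^b$-th roots of unity. Then $H^{2j}(BC,\Z_p)=\Z/p^b$, and $y$ restricts to $y(\lambda)$. As $C$ is central, the double coset formula reads
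\[
\bigl(\tr_{H_i}^{\Gamma_k}\psi_i^\ast y\bigr)|_C=[\Gamma_k:H_iC]\cdot\tr_{H_i\cap C}^{C}\bigl(\psi_i^\ast y|_{H_i\cap C}\bigr).
\]
Restriction from $C$ to $H_i\cap C$ is surjective in even degrees. Hence the right hand side is divisible by $[\Gamma_k:H_iC]\cdot[C:H_i\cap C]=[\Gamma_k:H_i]$. In particular, it vanishes if this index is at least $p^b$.

If the index is smaller, then $H_i$ contains $S_{b+c}$. Every element of $S_b$ is then a $p^c$-th power in $H_i$, so $\psi_i$ maps $S_b$ to $S$. Let $\kappa_i$ be an integral matrix which describes this map. We conclude that
\begin{equation}\label{eq:values}
(\theta^\ast y)(\lambda)\equiv\sum_{[\Gamma_k:H_i]<p^b}n_i\,[\Gamma_k:H_i]\cdot y(\kappa_i\lambda)\pmod{p^b}.
\end{equation}
By homogeneity, this holds for all cocharacters $\lambda$.

The classes $y$ span a subgroup of finite index in $R_j$. Moreover, the coefficients of a polynomial of degree at most $J$ are fixed rational linear combinations of finitely many of its values on the lattice. Neither of these facts involves $b$. So if $b$ is large enough, (\ref{eq:values}) shows that $\theta^\ast$ preserves $R_j$ for $1\leq j\leq J$ and agrees there with $\sum_in_i[\Gamma_k:H_i]\kappa_i^\ast$ modulo $p^a$. Terms of index at least $p^a$ can be dropped from this sum. The remaining $\kappa_i^\ast$ are special by Lemma \ref{lem:rigid}. This proves the assertion for $\B$.

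To pass to truncations, let $U\subseteq\bigoplus_{j=1}^J\End(R_j\otimes\Q)$ be the subgroup of operators with the asserted property. It is open. The groups $[\B_{\leq n},\B_{\leq n}]=[\B,\B_{\leq n}]$ are finitely generated $\Z_p$-modules, so the elements whose action lies outside $U$ form an inverse system of compact sets. Its limit is empty, since $[\B,\B]$ surjects onto $\varprojlim[\B,\B_{\leq n}]$. Hence these sets are empty for all large $n$.
\end{proof}

\subsection{A recurrence for determinants}\label{subsec:recurrence}
From now on we fix $N\geq3$. We choose a prime $d$ which does not divide $N\varphi(N)$, and we put
\[
a=N+2d\quad\text{and}\quad w=(N\varphi(N))^a .
\]
Note that $d$ does not divide $w$. For each prime $p$ dividing $N$, Section \ref{sec:groups} provides a group $G_p$. Let $G$ be the central product of these groups along their circles $T$. It contains each $G_p$ with index prime to $p$. Let $\G=G^d\rtimes\mathfrak S_d$ be the wreath product with the symmetric group, and define
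\[
\M:=\Sigma^\infty BT\ \vee\ (\Sigma^\infty_+B\G\wedge\Sigma^\infty BT).
\]
The rational cohomology of $B\G$ is the ring of symmetric polynomials in $x_1,\ldots,x_d$. Hence
\begin{equation}\label{eq:poincare}
\Pi(t):=\sum_jb_{2j}(\M)\,t^j=\frac t{1-t}\Bigl(1+\prod_{i=1}^d\frac1{1-t^i}\Bigr).
\end{equation}
Finally, we put
\[
Q(t)=\sum_iq_it^i:=(1-t^w)\prod_{i=1}^d(1-t^i)\quad\text{and}\quad j_0:=w+\deg Q .
\]

\begin{proposition}\label{prop:recurrence}
For every $J\geq j_0$ there is an integer $n\geq2J$ with the following property. Let $p$ divide $N$, let $\ell\geq1$, and let $\theta$ be a self-equivalence of the $p$-completion of $(\M^{\vee\ell})_{\leq n}$. Then the determinants $\Delta_j$ of $\theta^\ast$ on $H^{2j}(-,\Z_p)$ satisfy
\[
\prod_i\Delta_{j-i}^{\,q_i}\equiv1\pmod{N\Z_p}\quad\text{for }j_0\leq j\leq J .
\]
\end{proposition}

\begin{proof}
We choose $n$ such that Proposition \ref{prop:special} holds for all primes dividing $N$. All polynomials below have degree between $1$ and $J$.

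\textbf{Step 1:} Reduction to $B\Gamma$.

Each of the two summands of $\M$ is a retract of $\Sigma^\infty_+B(T\times\G)$. The subgroup $\Gamma\subseteq T\times\G$ has finite index $I$, with $v_p(I)=v_p(d!)<d$. The covering $B\Gamma\to B(T\times\G)$ and its transfer therefore give maps
\[
\B^{\vee2\ell}\stackrel{\iota}\longrightarrow(\M^{\vee\ell})^\wedge_p\stackrel{\rho}\longrightarrow\B^{\vee2\ell}
\]
such that $\rho^\ast\iota^\ast$ is multiplication by $I$. After inverting $p$, the map $\iota^\ast$ identifies the cohomology of the middle term with $L\otimes\Q$, where
\[
L=\bigl(e\Z_p[e]\oplus e\Z_p[e,x_1,\ldots,x_d]^{\mathfrak S_d}\bigr)^{\ell}\subseteq R^{2\ell}
\]
is a saturated submodule. Let $L_j$ be its part of degree $j$. The self-map $\rho\theta\iota$ of $(\B^{\vee2\ell})_{\leq n}$ acts on $L_j\otimes\Q$ as $\Theta_j:=I\theta^\ast$. By Proposition \ref{prop:special}, $\Theta_j$ preserves $L_j$. Modulo $p^a$, it is the restriction of a $2\ell\times2\ell$ matrix $\Phi$, independent of $j$, whose entries are combinations of special endomorphisms. The same argument for $\theta^{-1}$ shows that $I^2\Theta_j^{-1}$ preserves $L_j$.

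\textbf{Step 2:} A block triangular form.

For a partition $\mu$ with at most $d$ nonzero parts, let $m_\mu$ be the monomial symmetric polynomial. Then $L$ is the direct sum of blocks $L_{\mu,b}$ with $b\geq1$, spanned by the copies of $m_\mu e^b$. Such a block has rank $2\ell$ if $\mu$ is empty and rank $\ell$ otherwise. The \emph{type} of $\mu$ is the sequence $\mathbf r=(r_1,\ldots,r_s)$ of the multiplicities of its distinct nonzero parts, starting with the largest part.

Consider a special endomorphism with $e\mapsto\gamma e$. Setting $e=0$, it induces a substitution $f$ which sends each variable $x_l$ to a variable or to zero. For a monomial $\xi$ in $x_1,\ldots,x_d$, the endomorphism sends $\xi e^b$ to $\gamma^bf(\xi)e^b$ modulo $e^{b+1}$. If $f$ sends the variables in $\xi$ to distinct variables, then $f(\xi)$ has the same partition of exponents as $\xi$. Otherwise $f(\xi)$ is zero or involves fewer variables. So $\Phi$ is block triangular on $L/p^a$, if we order the blocks by increasing $b$ and then by decreasing number of parts.

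The monomials in $m_\mu$ correspond to sequences of disjoint subsets of $\{1,\ldots,d\}$ of sizes $r_1,\ldots,r_s$. The effect of $f$ on these sequences does not depend on the values of the parts. Therefore the diagonal block of $\Phi$ on $L_{\mu,b}/p^a$ depends only on $\mathbf r$ and $b$. For $b\geq w$ it is periodic in $b$ with period $w$, because $\gamma^{b+w}=\gamma^b$ for every $\gamma\in\Z/p^a$. We lift these diagonal blocks to matrices $\Phi_{\mathbf r,b}$ over $\Z_p$ with nonzero determinant, preserving the periodicity.

Let $\Theta'_j$ be a block triangular endomorphism of $L_j$ which has these diagonal blocks and is congruent to $\Theta_j$ modulo $p^a$. By Step 1, $\Theta_j^{-1}\Theta_j'$ is congruent to the identity modulo $p^{a-2d}=p^N$, and hence modulo $N\Z_p$. Let $\delta_{\mathbf r,b}$ be the class of $\det(I^{-1}\Phi_{\mathbf r,b})$ in the group $\mathcal A=\Q_p^\times/(1+N\Z_p)$, which we write additively. We have shown that the class of $\Delta_j$ in $\mathcal A$ is the coefficient of $t^j$ in
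\[
\Delta(t):=\sum_{\mathbf r}F_{\mathbf r}(t)\cdot\sum_{b\geq1}\delta_{\mathbf r,b}\,t^b\ \in\mathcal A[[t]],
\]
where $F_{\mathbf r}(t)\in\Z[[t]]$ counts the partitions of type $\mathbf r$ by size.

\textbf{Step 3:} The recurrence.

Put $k_i=r_1+\cdots+r_i$. Describing a partition by the differences between its consecutive distinct parts, we find
\[
F_{\mathbf r}(t)=\prod_{i=1}^s\frac{t^{k_i}}{1-t^{k_i}} .
\]
The $k_i$ are distinct elements of $\{1,\ldots,d\}$, so $F_{\mathbf r}(t)\prod_{i=1}^d(1-t^i)$ is a polynomial of degree $d(d+1)/2$. By periodicity, $(1-t^w)\sum_b\delta_{\mathbf r,b}t^b$ is a polynomial of degree less than $2w$. Hence $Q(t)\Delta(t)$ is a polynomial of degree less than $j_0$. For $j_0\leq j\leq J$, its $j$-th coefficient involves only coefficients of $\Delta(t)$ in degrees between $w$ and $J$. Its vanishing is the assertion of the proposition.
\end{proof}

By Lemma \ref{lem:det}, the exponents which come from conjugation are $jb_{2j}$. We now show that they violate the recurrence.

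\begin{lemma}\label{lem:pole}
Put $g_j=\sum_iq_i\cdot(j-i)\,b_{2(j-i)}(\M)$. For every prime $q\neq d$, infinitely many $g_j$ are prime to $q$.
\end{lemma}

\begin{proof}
We have $\sum_jg_jt^j=Q(t)\cdot t\,\Pi'(t)$. Reduce this rational function modulo $q$, and let $\zeta\in\overline{\mathbb F}_q$ be a primitive $d$-th root of unity. By (\ref{eq:poincare}), $\Pi$ has a simple pole at $\zeta$, so $\Pi'$ has a double pole there. Since $d$ does not divide $w$, the zero of $Q$ at $\zeta$ is simple. Thus the reduction of $Q\cdot t\,\Pi'$ has a pole and is not a polynomial.
\end{proof}

\section{Rational varieties with many stable homotopy types}\label{sec:varieties}
We keep the notation of Section \ref{subsec:recurrence}.

\subsection{Realizing the spectrum $\M$}
\begin{lemma}\label{lem:GS}
For every odd $m\geq3$ there is a smooth projective variety $Y$ of dimension $m$ with an $m$-connected map $Y\to B\G$, such that $H^{2\ast}(Y,\Q)$ is spanned by algebraic classes.
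\end{lemma}

\begin{proof}
Let $E$ be the representation of $G$ induced from the standard character of $T$. Then $T$ acts on $E$ by scalar multiplication. The character of $E$ vanishes outside $T$, so no other element acts as a scalar. Choose $k>m$. The finite group $\pi=\G/T^d$ acts on
\[
Z=\CP(E^{\oplus k})^d ,
\]
and the fixed locus of every nontrivial element has codimension at least $k$. Let $Y\subseteq Z/\pi$ be a general complete intersection of very ample divisors, of dimension $m$. It avoids the images of the fixed loci and is smooth. Its preimage $\widetilde Y$ is a smooth complete intersection of ample divisors in $Z$, on which $\pi$ acts freely. By the Lefschetz hyperplane theorem, the inclusion $\widetilde Y\to Z$ is $m$-connected. So is the induced map from $Y$ to the homotopy quotient of $Z$ by $\pi$.

Now $Z$ is the quotient of a product of $d$ unit spheres in $E^{\oplus k}$ by the free action of $T^d$. Its homotopy quotient by $\pi$ therefore fibers over $B\G$ with this product of spheres as fiber. The composite $Y\to B\G$ is $m$-connected.

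For $2j<m$, the group $H^{2j}(Y,\Q)=H^{2j}(Z,\Q)^\pi$ is spanned by algebraic classes. Since $m$ is odd, the hard Lefschetz theorem gives the remaining even degrees.
\end{proof}

\begin{proposition}\label{prop:W}
For every $n\geq1$ there is a smooth projective rational variety $W$ with $(\Sigma^\infty W)_{\leq n}\simeq\M_{\leq n}$, such that $H^{2\ast}(W,\Q)$ is spanned by algebraic classes.
\end{proposition}

\begin{proof}
Take $Y$ as in Lemma \ref{lem:GS} with $m\geq n+2$. Embed it with codimension $c\geq m$ in a projective space $\CP$, and let $W=Bl_Y(\CP)$, with exceptional divisor $D$. The statement about algebraic classes follows from the blow-up formula.

The projection to $Y$ and the line bundle $\mathcal O_D(1)$ define a $(2c-1)$-connected map $D\to Y\times BT$. Hence $D\to B\G\times BT$ is $m$-connected. Let $\CP^{c-1}\subseteq\CP$ be a linear subspace disjoint from $Y$. It embeds in $W$, and $\CP^{c-1}\to BT$ is also $m$-connected. The second summand of $\M$ is the fiber of the split projection $\Sigma^\infty_+(B\G\times BT)\to\Sigma^\infty_+B\G$. The inclusions of $\CP^{c-1}$ and $D$ in $W$ therefore define a map
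\[
f:\M\longrightarrow(\Sigma^\infty W)_{\leq n+1}.
\]
In integral homology, the blow-up formula gives an exact sequence
\[
0\longrightarrow\ker\bigl(H_k(D)\to H_k(Y)\bigr)\longrightarrow\widetilde H_k(W)\longrightarrow\widetilde H_k(\CP)\longrightarrow0 .
\]
For $k\leq n+1$, the homology of the second summand of $\M$ maps isomorphically onto the left term, and that of the first summand maps isomorphically onto the right term. Thus $f$ is an isomorphism on homology in degrees at most $n+1$, and hence on homotopy groups in degrees at most $n$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:examples} and \ref{thm:two}}
\begin{proof}[Proof of Theorem \ref{thm:examples}]
Since $d$ does not divide $\varphi(N)$, Lemma \ref{lem:pole} gives an integer $J\geq j_0$ with
\begin{equation}\label{eq:gcd}
\gcd\bigl(\varphi(N),g_{j_0},\ldots,g_J\bigr)=1 .
\end{equation}
Choose $n$ as in Proposition \ref{prop:recurrence}, and then $W$ as in Proposition \ref{prop:W}. The determinant classes of $W$ are algebraic, and $b_{2j}(W)=b_{2j}(\M)$ for $1\leq j\leq J$.

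Suppose that $f:(\Sigma^\infty W^\tau)^{\vee\ell}\to(\Sigma^\infty W^\sigma)^{\vee\ell}$ is an equivalence. Its determinants on integral cohomology are $\pm1$. For each prime $p$, Lemma \ref{lem:AM} identifies the $p$-completions of its source and target with that of $(\Sigma^\infty W)^{\vee\ell}$. So $f$ induces a self-equivalence $\theta_p$ of the $p$-completion of $(\M^{\vee\ell})_{\leq n}$. Put $u=(\chi(\tau)/\chi(\sigma))^\ell$. By Lemma \ref{lem:det}, the determinant of $\theta_p$ in degree $2j$, for $1\leq j\leq J$, is the $p$-component of
\[
\eta_j\cdot u^{\,jb_{2j}(\M)},
\]
where the sign $\eta_j$ does not depend on $p$. We apply Proposition \ref{prop:recurrence} at all primes dividing $N$ and obtain
\[
u^{g_j}\equiv\pm1\pmod N\quad\text{for }j_0\leq j\leq J .
\]
By (\ref{eq:gcd}), the class of $u$ in $(\Z/N)^\times/\pm1$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
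The implication (1)$\Rightarrow$(2) is Theorem \ref{thm:field}(1) for $K=\C$. Algebraic classes are absolute Hodge, so (2) implies (3). If (3) holds, then Theorem \ref{thm:examples} with $\tau=\mathrm{id}$ and $\ell=1$ shows that $\chi(\sigma)\equiv\pm1$ modulo $N$ for all $N$. For multiples $N$ of $4$, the sign is determined by $\chi(\sigma)$ modulo $4$. Hence $\chi(\sigma)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The implication (1)$\Rightarrow$(2) is Theorem \ref{thm:field}(2) for $K=\C$, and (2) clearly implies (3). If (3) holds, then Theorem \ref{thm:examples} with $\tau=\mathrm{id}$ and $\ell=2$ shows that $\chi(\sigma)^2\equiv\pm1$ modulo $N$ for all $N$. The sign is positive whenever $4$ divides $N$. Hence $\chi(\sigma)^2=1$.
\end{proof}

\begin{remark}
The group $\G$ is explicit. However, the integer $n$ comes from the compactness argument in Proposition \ref{prop:special}, so our proof gives no bound for the dimension of $W$ in terms of $N$.
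\end{remark}

\end{document}
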